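\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{Local coefficients and the concordance of fibered knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

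\begin{document}

\maketitle

\begin{abstract}
We consider fibered knots whose Alexander polynomials satisfy a generic
irreducibility condition. Two such knots are shown to be topologically
concordant only if they are isotopic, and a connected sum of them is shown to
be topologically slice only if its summands cancel in pairs. In particular,
the slice-ribbon conjecture holds for these sums, and a knot of this sort has
finite concordance order only if it is negative amphichiral.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Concordance and isotopy}

To a knot $K\subset S^{3}$, Kronheimer and Mrowka \cite{KM} attach concordance
invariants by taking instanton homology with local coefficients and then
changing base to a valuation ring. Like the signatures and the other known
invariants, these record a part of the knot type that survives concordance.
Behind all such constructions lies the question of how much survives in total.
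We shall show that for a generic fibered knot the whole knot type does.

Knots will be oriented, and $-K$ will be the mirror image of $K$ with its
orientation reversed. So $K\#-K$ is a ribbon knot.

\begin{definition}\label{def:generic}
Let $K$ be a fibered knot with fiber $F$ of genus $g\ge1$, monodromy $h$ and
Alexander polynomial $\Delta(T)$. We call $K$ \emph{generic} if:
\begin{enumerate}
\item[(a)] for each $k\ge1$, the characteristic polynomial of $h^{k}$ on
$H_{1}(F;\Q)$ is irreducible;
\item[(b)] in the case that $12$ divides $g$, the polynomial
$\Delta(T)/((T-\lambda)(T-\lambda^{-1}))$ is irreducible over $\Q(\lambda)$,
where $\lambda$ is a root of $\Delta$.
\end{enumerate}
\end{definition}

These are conditions on $\Delta$ alone. The first says that $\Delta$ is
irreducible and that no ratio of two distinct roots is a root of unity. Both
hold if $g\ge2$ and the Galois group of $\Delta$ has the largest possible
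order, $2^{g}g!$.

\begin{theorem}\label{thm:main}
Let $K_{1},\dots,K_{m}$ be generic fibered knots, and suppose that
$K_{1}\#\cdots\#K_{m}$ bounds a locally flat disk in $B^{4}$. Then $m$ is
even, and the knots can be numbered so that $K_{2i}$ is isotopic to
$-K_{2i-1}$ for all $i$.
\end{theorem}

The theorem determines every relation among these knots, in both the smooth
and the topological concordance groups.

\begin{corollary}\label{cor:main}
The following hold in either category.
\begin{enumerate}
\item Concordant generic fibered knots are isotopic. Indeed, a generic fibered
knot of genus $g$ is the only fibered knot of genus at most $g$ in its
concordance class.
\item A generic fibered knot $K$ has order two if it is isotopic to $-K$, and
has infinite order otherwise. The subgroup generated by all such knots is the
direct sum of these cyclic groups, one for each pair $\{K,-K\}$.
\item A connected sum of generic fibered knots is slice if and only if it is
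ribbon.
\end{enumerate}
\end{corollary}

\begin{remarks}
The closest earlier result is due to Miyazaki \cite{Miyazaki}. Building on the
theorem of Casson and Gordon about fibered ribbon knots \cite{CG}, he reached
the conclusion of Theorem~\ref{thm:main} for prime fibered knots with
irreducible Alexander polynomials, assuming that the sum is
\emph{homotopically ribbon}. That assumption makes the knot group surject onto
the group of the disk complement. Our task is to do without it. Baker
\cite{Baker} and Abe and Tagami \cite{AbeTagami} have used Miyazaki's theorem
to draw consequences from the slice-ribbon conjecture.

Unconditional independence results have been obtained for particular families
by computing signatures \cite{Litherland}, Casson--Gordon invariants
\cite{HKL}, or twisted Alexander polynomials and Blanchfield pairings
\cite{KL,CKP}. Here no invariant is computed. We reconstruct the monodromy
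from the concordance, and we need neither positivity of the monodromy nor
roots of $\Delta$ on the unit circle.

The theorem does not cover fibered knots whose Alexander polynomials are
reducible or cyclotomic. It therefore falls short of the slice-ribbon
conjecture for all fibered knots. See Section~\ref{sec:examples}.
\end{remarks}

\subsection*{Local coefficients and base change}

The proof shares with \cite{KM} the use of local coefficients and valuation
rings, but it involves no gauge theory. Let $\widetilde W$ be the infinite
cyclic cover of the exterior of a slice disk, and let $\Gamma$ be the largest
residually torsion-free nilpotent quotient of $\pi_{1}(\widetilde W)$. As in
the work of Cochran, Orr and Teichner \cite{COT} and of Cochran and Harvey
\cite{CH}, we take coefficients in a division ring $D$ containing the group
ring. Each fiber $F_{i}$ then has a homology group $V_{i}=H_{1}(F_{i};D)$, on
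which the monodromy acts semilinearly.

In Section~\ref{sec:module} we show that $V_{i}$ is a simple module. After a
base change, this becomes a question about complex frame fields on a sphere.
Duality then forces the modules $V_{i}$ to be isomorphic in groups
(Section~\ref{sec:disk}).

The main difficulty is that $\Gamma$ need not be finitely generated, and may
have much homology that does not come from the knots. In
Section~\ref{sec:fg} we deal with this by choosing an isomorphism
$V_{i}\to V_{j}$ of least complexity. The group elements that occur in it
generate a finitely generated group with the same first rational homology as
the fiber. In Section~\ref{sec:monodromy} we use the $\SL(2)$ representations
of that group to conjugate one monodromy to the other. Orientations are
treated in Section~\ref{sec:sign}.

\section{Review of division rings of fractions}
\label{sec:review}

\subsection*{The basic construction}

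All groups will be countable. We write $\Gamma_{n}$ for the largest
torsion-free nilpotent quotient of $\Gamma$ of class at most $n$. We say that
$\Gamma$ is \emph{RN} if it is residually torsion-free nilpotent.

Let $\Gamma$ be RN. Choose ordered bases for the rationalized quotients of its
lower central series, and order $\Gamma$ lexicographically. This order is
bi-invariant, and every non-trivial finitely generated subgroup has a non-zero
weakly monotone homomorphism to $\Z$. The formal sums $\sum a_{x}x$ with
rational coefficients and well-ordered support form the Malcev--Neumann
division ring. Let $D(\Gamma)$ be the division subring generated by
$\Q\Gamma$. We need three facts about it. The first two follow from Hughes'
uniqueness theorem \cite{Hughes,DHS}. For the third, see \cite{EL,JZ}.

\begin{enumerate}
\item[(D1)] The ring $D(\Gamma)$ is independent of the order. Automorphisms of
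$\Gamma$ extend to it, as does the involution $x\mapsto x^{-1}$. For a
subgroup $B$, the division subring generated by $\Q B$ is $D(B)$. If $\Gamma$
is nilpotent, then $D(\Gamma)$ is the Ore ring of fractions of $\Q\Gamma$.
\item[(D2)] If $B'$ is normal in $B$ with quotient $\Z^{b}$, then $D(B)$ is
the Ore ring of fractions of the crossed product $D(B')*\Z^{b}$.
\item[(D3)] For any non-principal ultrafilter, the quotient maps
$\Gamma\to\Gamma_{n}$ extend to an embedding of $D(\Gamma)$ in the
ultraproduct of the rings $D(\Gamma_{n})$.
\end{enumerate}

By (D2), a homomorphism $\phi:B\to\Z$ gives each element of $D(B)$ a Laurent
expansion, as a sum of \emph{components} that are homogeneous for $\phi$.
These expansions are compatible with passing to subgroups. The embedding in
(D3) commutes with automorphisms and with the involution, because it does so
on $\Q\Gamma$.

\subsection*{Complexity}

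The next construction is a version of the complexity introduced by Dicks,
Herbera and S\'anchez \cite{DHS}. An \emph{expression} is built from non-zero
rational numbers by the operations
\[
     a+bu,\qquad ab,\qquad a^{-1}.
\]
Here $a$ and $b$ are expressions, and $u$ is an element of $\Gamma$, called a
\emph{label}. No subexpression may have the value zero in $D(\Gamma)$. We give
each expression an ordinal rank. A number has rank $1$, and
\[
   |a+bu|=|a|\oplus|b|,\qquad |ab|=\omega^{|a|\oplus|b|},\qquad
   |a^{-1}|=\varepsilon_{|a|+1}.
\]
In these formulae $\oplus$ is the natural sum, which is strictly increasing in
each variable. The ordinals below $\omega^{\beta}$ are closed under $\oplus$.
Those below the epsilon number $\varepsilon_{\beta}$ are closed under
$\alpha\mapsto\omega^{\alpha}$ as well.

Conjugating an expression only conjugates its labels. It follows that each
non-zero $a\in D(\Gamma)$ can be written as $ex$, with $e$ an expression and
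$x\in\Gamma$. The least possible $|e|$ is the \emph{complexity} of $a$. It is
unchanged by multiplication by group elements. The complexity of a sum,
product or inverse is bounded by the three formulae above.

\begin{lemma}\label{lem:complexity}
Let $e$ be an expression with labels in $B$, and let $\phi:B\to\Z$ be a
homomorphism. If $\phi$ vanishes on all the labels, then $e$ is homogeneous of
degree zero. Otherwise, every non-zero component of $e$ has complexity less
than $|e|$.
\end{lemma}

\begin{proof}
The first assertion is clear. We prove the second by induction on $e$.

If $e=a+bu$, each component of $e$ is a component of $a$ plus a component of
$bu$. The claim follows if $\phi$ is non-zero on a label of $a$ or $b$. If it
is not, then $\phi(u)\ne0$, and the components are $a$ and $bu$.

If $e=ab$, each component is a finite sum of products of components. Each of
these products has complexity at most $\omega^{\beta}$ for some
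$\beta<|a|\oplus|b|$.

If $e=a^{-1}$, each component is obtained by finitely many sums and products
from the components of $a$ and the inverse of the lowest of them. All of these
have complexity below $\varepsilon_{|a|+1}$.
\end{proof}

\subsection*{Supports}

The support of an element depends on the order, but the subgroup that the
support generates does not. Related results can be found in \cite{Graeter}.

\begin{lemma}\label{lem:support}
An element $a\in D(\Gamma)$ lies in $D(B)$ if and only if $\supp(a)\subset B$.
The subgroup generated by $\supp(a)$ is finitely generated.
\end{lemma}

\begin{proof}
The condition is clearly necessary. Suppose that $\supp(a)\subset B$, and
argue by induction on complexity. Write $a=ex$ with $|e|$ least, and let
$\Sigma$ be generated by the labels of $e$. If $\Sigma$ is trivial then $a$ is
a monomial, and we are done. Otherwise, after multiplying on the right by the
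inverse of an element of the support, we may suppose that $x\in\Sigma$. We may
then replace $B$ by $B\cap\Sigma$.

Take a non-zero monotone $\phi:\Sigma\to\Z$. The components of $a$ are
subseries of $a$, so they lie in $D(B)$ by Lemma~\ref{lem:complexity} and
induction. This settles the case $\phi(B)=0$.

In the remaining case, choose $z\in B$ with $\phi(z)$ the positive generator
of $\phi(B)$, and set $\Sigma'=\phi^{-1}(\phi(B))$. By (D2), $D(\Sigma)$ is
the direct sum of the translates of $D(\Sigma')$ by coset representatives. So
$a\in D(\Sigma')$. Thus $a=\sum a_{n}z^{n}$ is a rational function of $z$ over
$D(\ker\phi)$, and its coefficients lie in $D(B\cap\ker\phi)$. Rationality
means that there are finitely many $q_{j}$, not all zero, with
\[
       \sum_{j}q_{j}\,(z^{j}a_{n-j}z^{-j})=0\qquad\text{for all large $n$.}
\]
This linear system has its coefficients in $D(B\cap\ker\phi)$, so it has a
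non-zero solution there. Hence $a\in D(B)$.

Finally, take $B$ to be generated by $\supp(a)$. A formula for $a$ in $D(B)$
involves only finitely many elements of $B$. The subgroup they generate
contains $\supp(a)$, so it is $B$.
\end{proof}

\section{The module of a fibered knot}
\label{sec:module}

\subsection*{Definition of the module}

Let $E$ be a division ring with an automorphism $t$. By a \emph{module} we
mean a finite-dimensional left $E$-vector space with a bijective semilinear
map, also called $t$. An object is \emph{periodic} if some positive power of
$t$ preserves it.

In this section $K$ is a generic fibered knot of genus $g\ge2$. The group
$S=\pi_{1}(F)$, based on the boundary, is free on generators
$x_{1},\dots,x_{2g}$. We write $\partial\in S$ for the boundary loop. Suppose
we have a non-trivial homomorphism $S\to E^{\times}$ which intertwines $h$, or
a power of $h$, with $t$. Then
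\[
       U(E)=H_{1}(F,*;E)=E^{2g}
\]
is a module. The matrix of $t$ is the Fox Jacobian of that power of $h$, which
lies in $\GL_{2g}(\Z S)$. There is a submodule of dimension $2g-1$,
\[
       V(E)=H_{1}(F;E)=\Bigl\{\,(a_{j})\Bigm|\sum a_{j}(x_{j}-1)=0\,\Bigr\}.
\]
Suppose also that $E$ has an involution which commutes with $t$ and inverts
the elements of $S$. Then $V(E)$ carries an invariant sesquilinear
intersection form, given on cycles by a matrix over $\Z S$. The form is
non-degenerate if $\partial\ne1$ in $E$.

If $E$ is commutative, then the boundary spans an invariant line in $V(E)$. We
write $C(E)$ for the quotient. It is the homology of the capped-off surface,
it has dimension $2g-2$, and its intersection form is non-degenerate.

\subsection*{Abelian coefficients}

Let $\Lambda$ be a finitely generated free abelian group containing
$H_{1}(F)$, with an automorphism $t$ extending a power of $h$. We call
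$\Lambda$ \emph{reduced} if every non-zero periodic subspace of
$\Lambda\otimes\Q$ contains $H_{1}(F;\Q)$.

Any such $\Lambda$ has a reduced quotient, after $t$ is replaced by a power.
To obtain one, divide by a periodic subspace that is maximal among those
meeting $H_{1}(F;\Q)$ trivially, and use
Definition~\ref{def:generic}(a). We can arrange that the quotient kills any
one given periodic subspace which meets $H_{1}(F;\Q)$ trivially.

\begin{proposition}\label{prop:abelian}
Let $\Lambda$ be reduced. Let $\kk$ be a finitely generated extension of $\Q$
with any automorphism $t$, and let $\KK$ be the field of fractions of
$\kk[\Lambda]$. Then the boundary line is the only proper non-zero periodic
subspace of $V(\KK)$. Every endomorphism of the module $C(\KK)$ is a scalar.
\end{proposition}

\begin{proof}
Put $n=2g$. Let $\TT\to\TT_{F}$ be the surjection of tori over $\kk$ dual to
the inclusion $H_{1}(F)\subset\Lambda$.

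\emph{Step 1: a proper periodic closed subset $Z\subset\TT$ has finite image
in $\TT_{F}$.} We use an argument of Bergman \cite{Bergman}. By \cite{BG}, the
tropicalization of $Z$ is a finite union of rational cones in
$\mathrm{Hom}(\Lambda,\R)$, of dimension $\dim Z$, and its projection is the
tropicalization of the closure of the image of $Z$. It is unaffected by
automorphisms of $\kk$. The maximal members among the spans of the cones are
therefore proper periodic rational subspaces. Since $\Lambda$ is reduced, they
annihilate $H_{1}(F)$. So the image of $Z$ has dimension zero.

\emph{Step 2: passage to a sphere.} Let $L\subset V(\KK)$ be periodic, of
dimension $r$. It defines a saturated subsheaf of $\cO_{\TT}^{n}$, and this is
a subbundle away from a proper periodic closed set. Embed $\kk$ in $\C$, and
take a holomorphic section of $\TT\to\TT_{F}$ near the identity. By Step~1, we
obtain a holomorphic subbundle of rank $r$ in
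\[
       \mathcal V=\Bigl\{\,(y,a)\Bigm|\sum a_{j}y_{j}=0\,\Bigr\}
\]
over a small punctured ball in $\C^{n}$. The coordinates are $y_{j}=x_{j}-1$.

Put $l=\min(r,n-1-r)$. Over $S^{2n-1}$, the bundle $\mathcal V$ is
topologically a sum of bundles of ranks $l$ and $n-1-l$. A clutching function
$\mathrm{diag}(\alpha,\beta)$ for this sum is homotopic to
$\mathrm{diag}(1_{l},(\alpha\oplus1)\beta)$. So $\mathcal V$ has $l$
everywhere independent sections. By the theorem of Atiyah and Todd \cite{AT},
it follows that
\begin{equation}\label{eq:AT}
      2^{l}\mid n,\qquad\text{and}\qquad 24\mid n\ \text{ if $l\ge2$}.
\end{equation}

We also have $r\ne n-2$. Otherwise the annihilator of our subbundle has rank
two and contains the section $y$. Since $n\ge3$, holomorphic line bundles on
the punctured ball are trivial and $H^{1}(\cO)=0$. So the annihilator has a
second section $\xi$, everywhere independent of $y$. This extends over the
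origin. The $2\times n$ matrix with rows $y$ and $\xi$ then drops rank at the
origin and nowhere else. That is impossible, because such a locus has
codimension at most $n-1$.

\emph{Step 3: the case that $12$ does not divide $g$.} By Step~2, a proper
non-zero periodic subspace is a line. Its sum with the boundary line is again
proper and periodic, so the two lines coincide.

\emph{Step 4: the case that $12$ divides $g$.} It is enough to show that
$C(\KK)$ has no proper non-zero periodic subspace, for the case $r=n-2$ has
been excluded already. Since $n\ge24$, \eqref{eq:AT} gives $3l<n-1$. So a
periodic subspace of $V(\KK)$ either has dimension less than $(n-1)/3$, in
which case we call it \emph{small}, or has dimension greater than $2(n-1)/3$.
The sum of two small subspaces is therefore small.

Suppose that $C(\KK)$ has a proper non-zero periodic subspace. Either it or
its orthogonal complement has a small preimage in $V(\KK)$, and this preimage
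has dimension at least two. Among all choices of $\kk$, take a small subspace
$L$ of the greatest dimension. It properly contains the boundary line.

The total ring of fractions of $\kk\otimes_{\Q}\kk$ is a finite product of
fields, each preserved by a power of $t$. Over each of them the two copies of
$L$ coincide, by maximality. Write the entries of the reduced echelon matrix
of $L$ as normalized fractions in lowest terms. Their coefficients $a$ satisfy
$a\otimes1=1\otimes a$, so they are rational. We may thus take $\kk=\Q$.

Let $\phi\in H^{1}(F;\Q(\lambda))$ be an eigenvector of $h$ with eigenvalue
$\lambda$. Let $Y\subset\mathrm{Hom}(\Lambda,\Q(\lambda))$ be the generalized
eigenspace of $t$ that maps onto the span of $\phi$. The restriction
$\Lambda\to Y^{*}$ is injective, since $\Lambda$ is reduced. So
$x\mapsto\exp(x|_{Y})$ embeds $\Q[\Lambda]$ in the ring of formal power series
on $Y$. Take coordinates in which $t$ is triangular. The least monomial, for a
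suitable graded lexicographic order, then defines an invariant valuation with
residue field $\Q(\lambda)$.

Reduction takes periodic subspaces of $U$ to periodic subspaces of
$H_{1}(F;\Q(\lambda))$, preserving dimensions and inclusions. It takes $V$ to
$\ker\phi$, and the boundary line to the span of the Poincar\'e dual of
$\phi$. On the quotient of these two spaces, $h$ has the characteristic
polynomial that appears in Definition~\ref{def:generic}(b). By (a) and (b),
every power of $h$ acts irreducibly there. The reduction of $L$ contradicts
this.

\emph{Step 5: endomorphisms.} By Step~1, an invariant non-zero element of
$\KK$ has no zeros or poles on $\TT$, so it is a monomial. Its exponent is
invariant, so it belongs to $\kk$. This applies to the coefficients of the
characteristic polynomial of an endomorphism of $C(\KK)$. Enlarge $\kk$ to a
splitting field of that polynomial, and extend $t$. An eigenspace is then a
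non-zero periodic subspace, so it is all of $C(\KK)$.
\end{proof}

\subsection*{Base change to a valuation ring}

Let $B$ be an RN group with an automorphism $t$. Call a module $U$ over $D(B)$
\emph{integral} if it is given as $D(B)^{n}$ with the matrix of $t$ in
$\GL_{n}(\Z B)$. The same matrix defines a module $U(E)$ for every equivariant
homomorphism $B\to E^{\times}$.

\begin{lemma}\label{lem:base-change}
Let $B$ be finitely generated, and let $\Lambda$ be a free abelian quotient to
which $t$ descends. Let $\kk_{0}$ be a number field. In each of the following
situations there is a field $\kk=\kk_{0}(z_{1},\dots,z_{N})$, with $t$ acting
linearly on the $z_{i}$, such that the conclusion holds for the field of
fractions $\KK$ of $\kk[\Lambda]$. The involution on $\KK$ fixes $\kk_{0}$,
negates the $z_{i}$ and inverts $\Lambda$.
\begin{enumerate}
\item If an integral module $U$ has a submodule $L$, then $U(\KK)$ has a
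submodule $L'$ of the same dimension. Any finite set of linear or sesquilinear
forms over $\Z B$ that vanish on $L$ can be required to vanish on $L'$.
\item If integral modules $U_{1}$ and $U_{2}$ have isomorphic submodules of
codimension one, then $U_{1}(\KK)$ and $U_{2}(\KK)$ have the same composition
factors of dimension greater than one.
\end{enumerate}
\end{lemma}

\begin{proof}
Each hypothesis amounts to finitely many equations and inequations in $D(B)$.
By (D3) it persists over some $D(B_{n})$. So we may suppose that $B$ is
nilpotent, and extend scalars to $\kk=\kk_{0}$. We now shrink $B$ and enlarge
$\kk$, in finitely many steps.

If $B\ne\Lambda$, let $Z$ be the intersection of the center of $B$ with the
kernel of $B\to\Lambda$. It is non-trivial and invariant, and $B/Z$ is
torsion-free. Let $\kk'$ be the field of fractions of the symmetric algebra on
$Z\otimes\kk$. Embed $\kk[Z]$ in $\kk'[[s]]$ by $z\mapsto\exp(sz)$, and form
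\[
       \mathcal R=\kk'[[s]]\otimes_{\kk[Z]}\kk[B].
\]
This is a crossed product of $B/Z$ over $\kk'[[s]]$. It is a Noetherian domain
containing $\kk[B]$, and $\mathcal R/s\mathcal R=\kk'[B/Z]$. Both $t$ and the
involution extend to $\mathcal R$, fixing the central element $s$. The
$s$-adic valuation extends to the Ore ring of fractions of $\mathcal R$, and
its residue division ring is the ring of fractions of $\kk'[B/Z]$.

For the first assertion, extend $L$ to the fractions of $\mathcal R$,
intersect with the standard lattice, and reduce modulo $s$. This preserves
dimension, invariance and the vanishing of the forms.

For the second, note that every subquotient of an integral module has an
invariant lattice. The composition factors of the reduction do not depend on
the lattice, by the usual Brauer--Nesbitt argument: any two lattices are
joined by a chain of pairs with
$s\mathcal L\subset\mathcal L'\subset\mathcal L$, and for such a pair both
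reductions are built from $\mathcal L/\mathcal L'$ and
$\mathcal L'/s\mathcal L$. So the classes of $U_{1}$ and $U_{2}$ in the
Grothendieck group continue to agree modulo one-dimensional modules.
\end{proof}

To apply the lemma to groups that are not finitely generated, we use the
following observation.

\begin{lemma}\label{lem:defined}
Let $\Gamma$ be RN, with an automorphism $t$. Let $U$ be an integral module
over $D(\Gamma)$ whose matrix lies in $\GL_{n}(\Z B')$, for a finitely
generated invariant subgroup $B'$. Then each submodule of $U$ is defined over
$D(B)$ for some finitely generated invariant $B\supset B'$.
\end{lemma}

\begin{proof}
Let $B$ be generated by $B'$ and the supports of the entries of the reduced
echelon matrix of the submodule. By Lemma~\ref{lem:support}, $B$ is finitely
generated, and it is the smallest subgroup containing $B'$ over which the
submodule is defined. The subgroups $t^{\pm1}(B)$ also contain $B'$, and the
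submodule is defined over them too. So $t(B)=B$.
\end{proof}

\begin{proposition}\label{prop:simple}
Let $\Gamma$ be RN, with an automorphism $t$. Let $S\to\Gamma$ be an
equivariant homomorphism that is injective on $H_{1}(\,\cdot\,;\Q)$ and does
not kill $\partial$. Then $V(D(\Gamma))$ has no proper non-zero periodic
subspace.
\end{proposition}

\begin{proof}
Such a subspace is defined over a finitely generated periodic subgroup $B$
containing the image of $S$. Take a reduced quotient $\Lambda$ of $H_{1}(B)$,
and apply Lemma~\ref{lem:base-change}(1). By Proposition~\ref{prop:abelian},
the subspace has dimension one. The same reasoning applies to its orthogonal
complement, which has dimension $2g-2\ge2$.
\end{proof}

\section{The exterior of a slice disk}
\label{sec:disk}

\subsection*{Duality}

From now on, $K_{1},\dots,K_{m}$ are as in Theorem~\ref{thm:main}, and we use
the notation $F_{i}$, $g_{i}$, $S_{i}$, $\partial_{i}$ and $h_{i}$
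accordingly. The exterior $W$ of the disk is a compact topological 4-manifold
with the homology of a circle. Its boundary fibers over the circle with fiber
\[
       \bar F=F_{0}\cup F_{1}\cup\dots\cup F_{m}.
\]
Here $F_{0}$ is a sphere with $m$ holes, on which the monodromy is the
identity. We place the base point in $F_{0}$.

Let $\widetilde W$ be the infinite cyclic cover, with deck transformation $t$.
The Wang sequence shows that $t-1$ is bijective on the reduced homology of
$\widetilde W$, and hence that its rational homology is finite-dimensional.
Milnor's duality theorem \cite{Milnor} provides a class in
$H_{3}(\widetilde W,\partial\widetilde W;\Q)$, with boundary $[\bar F]$, for
which the cap product
\begin{equation}\label{eq:Milnor}
   H^{j}(\widetilde W;M)\longrightarrow
   H_{3-j}(\widetilde W,\partial\widetilde W;M)
\end{equation}
is an isomorphism when $M=\Q$. By the five lemma, it is an isomorphism for
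every finite-dimensional unipotent local system $M$.

Put $\pi=\pi_{1}(\widetilde W)$, and let $\Gamma$ be its largest RN quotient.
Write $D=D(\Gamma)$ and $D_{n}=D(\Gamma_{n})$. We denote augmentation ideals
by $I$ and $I$-adic completions by a hat. The ring $\widehat{\Q\Gamma_{n}}$ is
a domain containing $\Q\Gamma_{n}$, and
$\Q\pi/I^{k}=\Q\Gamma/I^{k}=\Q\Gamma_{n}/I^{k}$ for $k\le n+1$. See
\cite{Passi}.

Call a 1-cycle on $\bar F$ with coefficients in $\widehat{\Q\Gamma_{n}}$
\emph{null} if it vanishes in $H_{1}(\widetilde W;\Q\Gamma_{n}/I^{k})$ for
every $k$.

\begin{lemma}\label{lem:null}
If $u$ and $v$ are null, then their intersection pairing $\langle u,v\rangle$
is zero in $\widehat{\Q\Gamma_{n}}$.
\end{lemma}

\begin{proof}
Let $M=\Q\Gamma_{n}/I^{k}$ and let $\xi\in M^{*}$. The module map $M\to M^{*}$
with $1\mapsto\xi$ takes $v$ to a cycle $\xi v$, which vanishes in
$H_{1}(\widetilde W;M^{*})$. The number $\xi(\langle u,v\rangle)$ is the
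intersection number of $u$ and $\xi v$. Now $u$ is the boundary of a class in
$H_{2}(\widetilde W,\partial\widetilde W;M)$. By \eqref{eq:Milnor}, its
Poincar\'e dual on $\bar F$ extends over $\widetilde W$. So that dual vanishes
on $\xi v$.
\end{proof}

\begin{lemma}\label{lem:first-order}
For $1\le i\le m$, the map $H_{1}(F_{i};\Q)\to H_{1}(\widetilde W;\Q)$ is
injective, and $\partial_{i}\ne1$ in $\Gamma_{2}$.
\end{lemma}

\begin{proof}
The kernel is invariant, and it is isotropic by \eqref{eq:Milnor}. So it is
zero, by irreducibility. The second quotient of the lower central series of
$\pi$, tensored with $\Q$, is the cokernel of
\[
     H_{2}(\widetilde W;\Q)\longrightarrow
     \textstyle\bigwedge^{2}H_{1}(\widetilde W;\Q).
\]
The element $\partial_{i}$ is represented by the symplectic bivector of
$F_{i}$, which is non-zero and fixed by $t$. Since $1$ is not an eigenvalue of
$t$ on $H_{2}(\widetilde W;\Q)$, this bivector is not in the image.
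\end{proof}

It follows that the curves $\partial F_{i}$ are acyclic over $D$. Setting
$V_{i}=H_{1}(F_{i};D)$, we obtain an orthogonal decomposition of modules,
\begin{equation}\label{eq:sum}
       H_{1}(\bar F;D)=V_{0}\oplus V_{1}\oplus\dots\oplus V_{m}.
\end{equation}
The module $V_{0}$ has a basis fixed by $t$. For $i\ge1$, the module $V_{i}$
is simple of dimension $2g_{i}-1$. This is Proposition~\ref{prop:simple} if
$g_{i}\ge2$, and is trivial if $g_{i}=1$. The same statements hold over
$D_{n}$ for $n\ge2$.

\subsection*{An invariant Lagrangian}

\begin{proposition}\label{prop:Lagrangian}
The module $H_{1}(\bar F;D)$ has a submodule $L$ with $L=L^{\perp}$. So does
$H_{1}(\bar F;D_{n})$, and there it can be taken to be spanned by null cycles
with coefficients in $\Q\Gamma_{n}$.
\end{proposition}

\begin{proof}
The class $[\bar F]\in H_{2}(\widetilde W;\Z)$ is fixed by $t$, so it is zero.
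The map $\bar F\to\widetilde W$ therefore extends over a compact oriented
3-manifold $N$. By Poincar\'e duality for $N$, the kernel $L(E)$ of
$H_{1}(\bar F;E)\to H_{1}(N;E)$ is its own orthogonal complement, for $E=D$
and for $E=D_{n}$.

Let $L_{n}$ be the kernel of $H_{1}(\bar F;D_{n})\to H_{1}(\widetilde
W;D_{n})$. It is invariant and contains $L(D_{n})$. Because $D_{n}$ is an Ore
localization, $L_{n}$ is spanned by cycles over $\Q\Gamma_{n}$ that bound in
$\widetilde W$. These are null, so $L_{n}$ is isotropic by
Lemma~\ref{lem:null}. Hence $L_{n}=L(D_{n})$.

Since $N$ is compact, $L(D)$ becomes the ultraproduct of the $L(D_{n})$ under
the extension of scalars in (D3). So $L(D)$ is invariant too.
\end{proof}

\begin{corollary}\label{cor:injective}
If $g_{i}\ge2$, then $\widehat{\Q S_{i}}\to\widehat{\Q\Gamma}$ is injective.
In particular, $S_{i}$ embeds in $\Gamma$.
\end{corollary}

\begin{proof}
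Suppose not, and take a non-zero $r$ in the kernel, of least $I$-adic order.
Write $r=\sum r_{j}(x_{j}-1)$. Some $r_{j}$ has smaller order, so it is not in
the kernel. Choose $n\ge2$ such that the image $u$ of $(r_{j})$ in
$(\widehat{\Q\Gamma_{n}})^{2g_{i}}$ is non-zero.

The chain $u$ is a cycle on $F_{i}$. It is null, because the isomorphism
\[
       H_{1}(\pi;\Q\pi/I^{k})=I^{k}/I^{k+1}
\]
takes the class of $(r_{j})$ to the image of $r$.

Over $D_{n}$, the summand $V_{i}$ is simple and non-degenerate, so it meets
$L_{n}$ trivially. Since $L_{n}=L_{n}^{\perp}$, the projection of $L_{n}$ to
$V_{i}$ is onto. Choose null cycles $v_{1},\dots,v_{2g_{i}-1}$ over
$\Q\Gamma_{n}$ whose projections form a basis. The cycle condition and the
equations $\langle u,v_{l}\rangle=0$ together say that $uM=0$, where $M$ is a
square matrix over $\Q\Gamma_{n}$ that is invertible over $D_{n}$. Clearing
denominators in $M^{-1}$ gives $ud=0$ for a non-zero $d\in\Q\Gamma_{n}$. So
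$u=0$, a contradiction.
\end{proof}

\section{A finitely generated group}
\label{sec:fg}

In this section and the next, we suppose that two of the modules in
\eqref{eq:sum} are isomorphic, say $V_{1}\cong V_{2}$, and that their common
genus $g$ is at least $2$.

\begin{proposition}\label{prop:fg}
After $S_{2}$ is replaced by a conjugate in $\Gamma$, there are finitely
generated subgroups $G\subset\Sigma$ of $\Gamma$, both containing $S_{1}$ and
$S_{2}$, with the following properties.
\begin{enumerate}
\item Some power $\tau=t^{k}$ preserves $G$. It acts on $S_{1}$ as
$h_{1}^{k}$, and on $S_{2}$ as $h_{2}^{k}$ followed by conjugation by an
element of $G$.
\item The groups $S_{1}$ and $S_{2}$ span the same subspace of $H_{1}(G;\Q)$.
\item The map $H_{1}(S_{1};\Q)\to H_{1}(\Sigma;\Q)$ is onto.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The choice of isomorphism.} We work in the skew Laurent ring
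$D[t^{\pm1}]$. Choose a basis of $V_{i}$ defined over $D(S_{i})$, and let
$P_{i}$ be $t^{-1}$ times the matrix of $t$ in this basis. Call a non-zero
square matrix $\Theta$ over $D$ an \emph{intertwiner} if
\begin{equation}\label{eq:intertwiner}
       P_{1}^{k}\,\Theta=\Theta\,xP_{2}^{k}x^{-1}
\end{equation}
for some $k\ge1$ and $x\in\Gamma$. This says that $\Theta x$ is the matrix of
a linear map $V_{1}\to V_{2}$ commuting with $t^{k}$. So intertwiners exist,
and they are invertible by Proposition~\ref{prop:simple}. The set of them is
preserved by right multiplication by $\Gamma$.

Define the complexity of a matrix as the natural sum of the complexities of
its non-zero entries. Choose an intertwiner $\Theta_{0}$ of least complexity.
Write its non-zero entries as $e_{ab}x_{ab}$, with expressions $e_{ab}$ of
least rank. After right multiplication by a group element, we may suppose that
one of the $x_{ab}$ is $1$. Let $x_{0}$ be the element that accompanies
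$\Theta_{0}$ in \eqref{eq:intertwiner}. Define $\Sigma$ to be the group
generated by $S_{1}$, by $x_{0}S_{2}x_{0}^{-1}$, by the $x_{ab}$, and by the
labels of the $e_{ab}$.

Next choose $y\in\Sigma$ in the support of an entry of $\Theta_{0}$. Put
$\Theta=\Theta_{0}y^{-1}$ and $x=yx_{0}$, and replace $S_{2}$ by
$xS_{2}x^{-1}$. Let $G\subset\Sigma$ be generated by $S_{1}$, $S_{2}$ and the
supports of the entries of $\Theta$. By Lemma~\ref{lem:support}, $G$ is
finitely generated and $\Theta$ has entries in $D(G)$. One of the supports
contains $1$.

\emph{Invariance of $G$.} Let $\tau$ be conjugation by $t^{k}$, and put
$u=\tau(x)x^{-1}$. Equation \eqref{eq:intertwiner} says that $\Theta$ is fixed
by the bijection
\begin{equation}\label{eq:Phi}
     \Phi(X)=P_{1}^{-k}\,X\,xP_{2}^{k}x^{-1}=A_{1}^{-1}\,\tau(X)\,u\,A_{2},
\end{equation}
where $A_{i}$ is an invertible matrix over $D(S_{i})$. So $\tau(\Theta)u$ has
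entries in $D(G)$, and $\Theta\,\tau^{-1}(u)$ has entries in
$D(\tau^{-1}(G))$. Since one of the supports contains $1$, we conclude that
$u\in G$, and then that $\tau$ maps all the supports into $G$. Also
$\tau(S_{1})=S_{1}$ and $\tau(S_{2})=uS_{2}u^{-1}$. Thus $\tau(G)\subset G$.
The same argument with $-k$ in place of $k$ gives equality. This proves (1).

\emph{The groups $S_{1}$ and $S_{2}$ together span $H_{1}(\Sigma;\Q)$.} Let
$\psi:G\to\Z$ be any homomorphism vanishing on $S_{1}$ and $S_{2}$, and let
$\Theta_{\psi}$ be the component of lowest degree of the matrix $\Theta$.

Only finitely many matrices $\Theta_{\psi}$ arise. Indeed, let $G'$ be the
common kernel of all such $\psi$. By (D2) we can write $\Theta=a^{-1}Y$, where
$a$ and the entries of $Y$ lie in $D(G')*(G/G')$. Then
$\Theta_{\psi}=a_{\psi}^{-1}Y_{\psi}$, and $a$ and $Y$ are finite sums. (This
is the finiteness of the faces of a Newton polytope, as in \cite{FL}.)

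By \eqref{eq:Phi}, we have $\Phi(\Theta_{\psi})=\Theta_{\psi\circ\tau^{-1}}$.
So $\Phi$ permutes this finite set, and some power of $\Phi$ fixes each
member. Every $\Theta_{\psi}$ is therefore an intertwiner.

Now suppose that $\phi:\Sigma\to\Z$ is non-zero and vanishes on $S_{1}$ and
$S_{2}$. The lowest component of $\Theta_{0}$ is $\Theta_{\psi}\,y$, with
$\psi=\phi|_{G}$, so it is an intertwiner. If $\phi$ is non-zero on a label,
then this component has smaller complexity than $\Theta_{0}$, by
Lemma~\ref{lem:complexity}. If $\phi$ vanishes on the labels, then it is
non-zero on some $x_{ab}$. The entries of $\Theta_{0}$ are then homogeneous,
but not all of one degree. So the lowest component omits an entry, and again
has smaller complexity. Both cases contradict the choice of $\Theta_{0}$.

\emph{Comparison of $S_{1}$ and $S_{2}$.} Let $E_{i}\subset H_{1}(G;\Q)$ be
the span of $S_{i}$. By Lemma~\ref{lem:first-order} it is a copy of
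$H_{1}(F_{i};\Q)$, and $\tau$ acts irreducibly on it. Suppose that
$E_{1}\ne E_{2}$, so that $E_{1}\cap E_{2}=0$. After replacing $k$ by a
multiple, we can find a quotient $\Lambda$ of $H_{1}(G)$ that kills $S_{2}$
and is reduced for the knot $K_{1}$.

Consider two integral modules over $D(G)$, for the automorphism $\tau$. Let
$U_{1}$ have as its matrix the Fox Jacobian of $h_{1}^{k}$. Let $U_{2}$ have
$u$ times the Fox Jacobian of $h_{2}^{k}$. By \eqref{eq:Phi}, $\Theta$ is an
isomorphism between submodules of codimension one. Apply
Lemma~\ref{lem:base-change}(2), with $\kk_{0}$ a splitting field for the
Alexander polynomial of $K_{2}$.

The matrix of $U_{2}(\KK)$ is a monomial times an integer matrix, and the
latter is triangularizable over $\kk_{0}$. So all the composition factors of
$U_{2}(\KK)$ have dimension one. But by Proposition~\ref{prop:abelian},
$U_{1}(\KK)$ has the factor $C(\KK)$, of dimension $2g-2\ge2$. This
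contradiction proves (2). Together with the previous step, it proves (3).
\end{proof}

\section{Recovering the monodromy}
\label{sec:monodromy}

\subsection*{Statement of the result}

Condition (a) in Definition~\ref{def:generic} prevents any power of $h_{i}$
from fixing an essential non-peripheral simple closed curve. So $h_{i}$ is
pseudo-Anosov. In this section, isotopies need not fix the boundary pointwise.

\begin{proposition}\label{prop:conjugate}
If $V_{1}\cong V_{2}$ and $g\ge2$, then there is a homeomorphism
$f:F_{2}\to F_{1}$, possibly orientation-reversing, such that $fh_{2}f^{-1}$
is isotopic to $h_{1}$. It commutes with the maps from $H_{1}(F_{1})$ and
$H_{1}(F_{2})$ to $H_{1}(\widetilde W;\Q)$.
\end{proposition}

\subsection*{Traces}

Let $R=\mathrm{Hom}(S_{1},\SL(2,\C))$, and let $\cA$ be the ring of
conjugation-invariant regular functions on $R$. It has a basis indexed by
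isotopy classes of multicurves, each basis element being the product of the
traces of the components \cite{PS}. Let $c$ be the trace of $\partial_{1}$,
let $\Omega$ be an algebraic closure of $\C(c)$, and put
\[
       \cA_{\Omega}=\cA\otimes_{\C[c]}\Omega,\qquad
       X=\mathrm{Spec}\,\cA_{\Omega}.
\]
So $X$ is the character variety with generic boundary trace. It is smooth, and
$h_{1}$ acts on it.

\begin{lemma}\label{lem:X}
The variety $X$ is connected and has no non-trivial connected finite \'etale
cover. It contains no $h_{1}$-periodic hypersurface. In particular, the
periodic elements of $\cA_{\Omega}$ belong to $\Omega$.
\end{lemma}

\begin{proof}
Fix a transcendental boundary trace in $(-2,2)$. By Simpson's correspondence
\cite{Simpson}, the complex character variety with this boundary trace is
homeomorphic to a moduli space of rank-two parabolic Higgs bundles with fixed
determinant and generic weights. Boden and Yokogawa \cite{BY} show that this
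space is connected and simply connected. Both that variety and $X$ are
obtained by extension of scalars from one variety over $\overline{\Q(c)}$. The
first assertion follows.

Suppose there is a periodic hypersurface. The union of its conjugates over
$\C(c)$ gives a periodic, conjugation-invariant hypersurface in $R$, with no
component in a level set of $c$. The coordinate ring of $R=\SL(2,\C)^{2g}$ is
factorial and its units are constant. So this hypersurface has an equation
$p\in\cA$ that is an eigenvector for a power of $h_{1}$. That power permutes
the finitely many multicurves occurring in $p$. They are therefore peripheral,
and $p\in\C[c]$, a contradiction. The last assertion follows by taking level
sets.
\end{proof}

Let $G\subset\Sigma$ and $\tau=t^{k}$ be as in Proposition~\ref{prop:fg}.

\begin{lemma}\label{lem:rho}
The tautological representation of $S_{1}$ extends to a representation $\rho$
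of $G$ in $\SL(2)$, over the algebraic closure of $\C(R)$, with these
properties.
\begin{enumerate}
\item All its traces lie in $\cA_{\Omega}$. After $k$ is replaced by a
multiple, the map $x\mapsto\tr\rho(x)$ intertwines $\tau$ with $h_{1}^{k}$.
\item If $\tr\rho(x)=\pm2$, then $\rho(x)=1$.
\item The group $\bar G=\rho(G)$ is torsion-free, and the map $G\to
H_{1}(\widetilde W;\Q)$ factors through it.
\item For $i=1,2$, the representation is faithful on $S_{i}$, and
non-isotopic essential simple closed curves on $F_{i}$ have different traces.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\widehat{\Q S_{1}}\to\widehat{\Q\Sigma}$ is onto by
Proposition~\ref{prop:fg}(3), and it is injective by
Corollary~\ref{cor:injective}. We obtain a homomorphism from $\Sigma$ to
$1+I\subset\widehat{\Q S_{1}}$. On $G$ it intertwines $\tau$ with $h_{1}^{k}$,
because $\widehat{\Q S_{1}}\to\widehat{\Q\Gamma}$ is injective and
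equivariant.

Let $\hat\cO$ be the completed local ring of $R$ at the trivial
representation. The tautological representation extends to a ring homomorphism
$\widehat{\Q S_{1}}\to M_{2}(\hat\cO)$. Let $\rho$ be the resulting
representation of $\Sigma$. Its image lies in the congruence subgroup, which
is torsion-free. Its determinant is trivial on $S_{1}$, and hence on $\Sigma$.
The linear term of $\rho(x)$ records the class of $x$ in
$H_{1}(\Sigma;\Q)=H_{1}(S_{1};\Q)$. This proves (3).

Let $\Sigma$ be generated by $S_{1}$ and $y_{1},\dots,y_{s}$. By
Proposition~\ref{prop:fg}(3), there are $s$ relations whose matrix of exponent
sums in the $y_{j}$ is non-singular. Regard them as equations for the
$\rho(y_{j})$. Their Jacobian is invertible at the trivial representation. So
the formal solution is unique, and it converges and is algebraic over $\C(R)$.

The implicit function theorem applies equally in $\SU(2)$. So at points of
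$\SU(2)^{2g}$ near the trivial representation, $\rho$ takes values in
$\SU(2)$. A holomorphic germ that vanishes at those points is zero. This
proves (2), since $\tr\rho(x)$ has the value $2$ at the trivial representation
and so cannot be $-2$.

By Proposition~\ref{prop:fg}(2), restriction to $S_{2}$ defines a germ of a
biholomorphism from $R$ to $\mathrm{Hom}(S_{2},\SL(2,\C))$. So $\rho$ is a
generic representation of both free groups, and (4) follows.

The traces of $\rho(G)$ generate a finitely generated ring. They are
conjugation-invariant algebraic functions, so they generate a finite extension
of the field of fractions of $\cA$. The automorphism $\tau$ acts on this
extension and fixes $c$. After passing to a power, we may suppose that it
fixes all the elements that are algebraic over $\C(c)$. It then acts on the
compositum with $\Omega$.

Consider the normalization of $X$ in this compositum. Its branch divisor is
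periodic, so it is empty by Lemma~\ref{lem:X}. By purity of the branch locus
the cover is \'etale, and it is therefore trivial. Thus the traces are
rational functions on $X$. The union of their polar divisors has finitely many
components and is periodic, so it is empty too. This proves (1).
\end{proof}

\subsection*{A valuation and a tree}

The next step borrows an idea from the work of March\'e and Simon \cite{MS}: a
valuation that is nowhere positive on the ring of traces gives an action on a
tree with small stabilizers. Let $\ell$ be the attracting measured lamination
of $h_{1}$, and let $\mu$ be the dilatation.

\begin{lemma}\label{lem:valuation}
There is a real valuation $v$ on $\cA_{\Omega}$, trivial on $\Omega$, such
that $v(p)\le0$ for every non-zero $p$. With $\ell$ suitably scaled, it
satisfies $v(\tr\alpha)=-i(\alpha,\ell)$ for all $\alpha\in S_{1}$.
\end{lemma}

\begin{proof}
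Let $\gamma$ be a non-separating simple closed curve on $F_{1}$. Bend the
generic representation along $\gamma$, using the matrix
$\mathrm{diag}(w,w^{-1})$ in an eigenbasis for $\gamma$. This turns each
non-zero $p\in\cA_{\Omega}$ into a non-zero Laurent polynomial in $w$. Let
$d_{\gamma}(p)$ be its top degree. Then $-d_{\gamma}$ is a valuation that is
trivial on $\Omega$. We have $d_{\gamma}(\tr\alpha)=i(\alpha,\gamma)$, as one
sees from the growth of lengths under Fenchel--Nielsen twisting, Fuchsian
representations being Zariski dense.

The eigenvalues of $\gamma$ do not lie in the function field of $X$. If they
did, they would be non-constant units of $\cA_{\Omega}$, and extracting a
suitable root would contradict Lemma~\ref{lem:X}. So there is a Galois
automorphism exchanging them. This has the effect of replacing $w$ by
$w^{-1}$. Hence the bottom degree of $p$ is minus its top degree, and
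$d_{\gamma}(p)\ge0$.

Now define $-v$ as an ultralimit of $\mu^{-n}d_{h_{1}^{n}\gamma}$. The
laminations $\mu^{-n}h_{1}^{n}\gamma$ converge to a positive multiple of
$\ell$. So the limit has the stated values on traces. It is finite on every
$p$, because $p$ is a polynomial in traces.
\end{proof}

Extend $v$ to the field over which $\rho$ is defined. Then $\bar G$ acts on
the associated $\R$-tree $\cT$, and the translation length of $x$ is
$2\max(0,-v(\tr x))$. See \cite{MorganShalen}. The minimal subtree of $S_{1}$
is determined by its length function, so it is dual to $\ell$. Both
$\partial_{1}$ and $\partial_{2}$ fix points of $\cT$, because their traces
are periodic and so belong to $\Omega$.

Suppose that an element of $\bar G$ has trace congruent to $\pm2$ modulo the
maximal ideal of the valuation ring. Then its trace equals $\pm2$ by
Lemma~\ref{lem:valuation}, and it is the identity by Lemma~\ref{lem:rho}(2).
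This applies to an element that fixes a tripod, since such an element reduces
to $\pm1$. It also applies to the commutator of two elements that fix an arc,
since these reduce to simultaneously triangular matrices. So tripod
stabilizers are trivial and arc stabilizers are abelian.

It follows that an arc $J$ with non-trivial stabilizer has the same stabilizer
as each of its subarcs. For if $y\ne1$ fixes $J$ and $x$ fixes a subarc, then
$x$ commutes with $y$. So $x$ preserves the fixed set of $y$. That set is an
interval, since it contains no tripod, and $x$ must fix all of it.

For actions with these properties, the Rips theorem takes the following form
\cite[Theorem 5.1]{Guirardel}. Let a finitely generated group act minimally
and non-trivially, and suppose that it is freely indecomposable relative to
finitely many subgroups that fix points. Then the tree is a graph of actions.
That is, it is covered by an invariant family of subtrees, any two of which
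meet in at most one point. The stabilizer of each subtree acts on it either
simplicially, or as on a line, or, modulo the kernel of the action, as a
2-orbifold group acts on the tree dual to an arational measured foliation. The
subtrees and their points of intersection are the vertices of a minimal
simplicial tree, the \emph{skeleton}.

\begin{lemma}\label{lem:amalgam}
There is a decomposition $\bar G=S_{1}*_{\langle\partial_{1}\rangle}B$ in
which $\partial_{2}$ is conjugate into $S_{1}$ or into $B$.
\end{lemma}

\begin{proof}
Take the Grushko decomposition of $\bar G$ relative to $\partial_{1}$ and
$\partial_{2}$. A surface group is freely indecomposable relative to its
boundary, so $S_{1}$ lies in one factor $\bar G_{1}$. Apply the Rips theorem
to the minimal subtree of $\bar G_{1}$.

The tree dual to $\ell$ is indecomposable, so it lies in a single member of
the covering \cite[Section 1]{Guirardel}. Let $Q\supset S_{1}$ be the
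stabilizer of that member. The tree dual to $\ell$ is neither simplicial nor a
line, so the action of $Q$ is of the third kind. Its kernel fixes a tripod and
is trivial. Since $\bar G$ is torsion-free, $Q$ is the group of a compact
surface. The element $\partial_{1}$ fixes a point, so it is peripheral in $Q$.
An injection of surface groups that takes boundary to boundary is induced by a
covering, so $S_{1}$ has finite index in the free group $Q$.

By Lemmas~\ref{lem:first-order} and \ref{lem:rho}(3), the map
$H_{1}(S_{1};\Q)\to H_{1}(Q;\Q)$ is injective. So the rank of $Q$ is at least
$2g$, and the index is one.

The edges of the skeleton at the vertex $Q=S_{1}$ have point stabilizers of
$S_{1}$ as their edge groups. None of these is trivial, because $\bar G_{1}$
has no relative free splitting. The points with non-trivial stabilizer form a
single orbit, with stabilizer $\langle\partial_{1}\rangle$. So
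$\bar G_{1}=S_{1}*_{\langle\partial_{1}\rangle}B'$, where we take
$B'=\langle\partial_{1}\rangle$ if there is no edge. An element that fixes a
point of the $\R$-tree fixes a vertex of the skeleton. We may therefore take
$B$ to be the free product of $B'$ with the other Grushko factors.
\end{proof}

\subsection*{Proof of the proposition}

Consider the action of $S_{2}$ on the Bass--Serre tree of
Lemma~\ref{lem:amalgam}. Suppose that it has no fixed point. Since
$\partial_{2}$ fixes a vertex, transversality provides an essential
non-peripheral simple closed curve $\beta$ on $F_{2}$ that fixes an edge. Then
$\beta$ is conjugate to a power of $\partial_{1}$, so its trace is invariant.
By Lemma~\ref{lem:rho}(1) and (4), $h_{2}^{k}$ fixes $\beta$. This is
impossible.

So $S_{2}$ is conjugate into $S_{1}$ or into $B$. There is a homomorphism
$\bar G\to H_{1}(S_{1})$ that kills $B$ and is onto when restricted to
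$S_{1}$. By Proposition~\ref{prop:fg}(2), it does not kill $S_{2}$. Hence
$S_{2}$ is conjugate into $S_{1}$.

The image of $\partial_{2}$ fixes a point of $\cT$, so it is peripheral in
$S_{1}$. The inclusion is therefore induced by a covering
$f:F_{2}\to F_{1}$, which is a homeomorphism because the genera agree. It
commutes with the maps to $H_{1}(\widetilde W;\Q)$ by Lemma~\ref{lem:rho}(3).

Put $h'=fh_{2}f^{-1}$. By Lemma~\ref{lem:rho}(1) and (4), the maps $h'^{k}$
and $h_{1}^{k}$ have the same effect on every isotopy class of simple closed
curves. So they are isotopic. It follows that $h'$ and $h_{1}$ have the same
invariant laminations and the same dilatation, and that $h_{1}^{-1}h'$ has
finite order. Both maps act on $H_{1}(F_{1})\subset H_{1}(\widetilde W;\Q)$ as
$t$ does. A mapping class of finite order that acts trivially on homology is
trivial. This completes the proof of Proposition~\ref{prop:conjugate}. \qed

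\section{Orientations and the proof of the theorem}
\label{sec:sign}

Suppose that $g=g_{1}\ge2$, and let $J$ be the set of $j\ge1$ with
$V_{j}\cong V_{1}$. For each $j\in J$, Proposition~\ref{prop:conjugate} gives
a homeomorphism $f_{j}:F_{j}\to F_{1}$. We take $f_{1}$ to be the identity.
Let $\epsilon_{j}=\pm1$ be the degree of $f_{j}$.

\begin{lemma}\label{lem:sign}
We have $\epsilon_{j}=-1$ for some $j\in J$.
\end{lemma}

\begin{proof}
The module \eqref{eq:sum} is semisimple, and $V_{J}=\bigoplus_{j\in J}V_{j}$
is one of its isotypic components. It is orthogonal to the other components.
So the submodule $L$ of Proposition~\ref{prop:Lagrangian} meets $V_{J}$ in an
isotropic submodule $L_{J}$ of half the dimension.

By Lemma~\ref{lem:defined}, $L_{J}$ is defined over a finitely generated
invariant subgroup $B$ that contains $S_{j}$ for all $j\in J$. Let $\Lambda$
be a quotient of the image of $B$ in $H_{1}(\widetilde W;\Q)$ that is reduced
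for $K_{1}$. Apply Lemma~\ref{lem:base-change}(1), with $\kk_{0}=\Q$ and with
$t$ replaced by a power. We obtain an isotropic submodule of
$\bigoplus_{j\in J}H_{1}(F_{j};\KK)$, of dimension $|J|(2g-1)/2$. This is
greater than $|J|$. So the submodule has non-zero image when we divide by the
boundary lines.

The maps $f_{j}$ commute with the homomorphisms to $\Lambda$. They also
commute with the monodromies up to boundary twists, which act trivially on the
capped-off surfaces. So they identify the quotient with a sum of copies of the
module $C(\KK)$ of the knot $K_{1}$, the form on the $j$-th copy being
multiplied by $\epsilon_{j}$.

By Proposition~\ref{prop:abelian}, a simple submodule of this sum is the image
of a map $w\mapsto(a_{j}w)_{j\in J}$, for scalars $a_{j}\in\KK$ that are not
all zero. One such submodule is isotropic, and for it we have
\[
       \sum_{j\in J}\epsilon_{j}\,a_{j}\bar a_{j}=0.
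\]
Evaluate this at a general point where the variables $z_{i}$ are imaginary and
the character of $\Lambda$ is unitary. There the involution becomes complex
conjugation. So the $\epsilon_{j}$ cannot all be positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The only generic fibered knot of genus one is the figure-eight knot, which is
isotopic to its negative. If all the summands have genus one, then $m$ is even
by the Fox--Milnor condition, and we are done.

Otherwise we may suppose that $g_{1}\ge2$. By Lemma~\ref{lem:sign}, there is
some $j\ne1$ for which an orientation-reversing homeomorphism conjugates
$h_{j}$ to $h_{1}$. The knot $-K_{1}$ has monodromy $h_{1}$ on the surface
$F_{1}$ with its orientation reversed. So the exteriors of $K_{j}$ and
$-K_{1}$ are homeomorphic, by a map that preserves both the orientation and
the direction of the fibration. By the theorem of Gordon and Luecke \cite{GL},
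this map takes meridians to meridians. Hence $K_{j}$ is isotopic to $-K_{1}$.
The sum of the remaining $m-2$ knots is slice, and the theorem follows by
induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $K$ is generic then so is $-K$. All the assertions are now immediate,
except for the second sentence of (1). Suppose that $K'$ is fibered, of genus
at most $g$, and concordant to $K$. By the Fox--Milnor condition, the
irreducible polynomial $\Delta_{K}$ divides $\Delta_{K'}$. So the two
polynomials agree, and $K'$ is generic.
\end{proof}

\section{Examples and further questions}
\label{sec:examples}

\paragraph{Example A.}
Condition (a) holds if $\Delta$ is irreducible and has a root whose absolute
value is shared by no other root. For if the ratio of two distinct roots were
a root of unity, then by Galois conjugation every root would belong to such a
pair. The knot $8_{12}$ is an example. Its polynomial
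$T^{4}-7T^{3}+13T^{2}-7T+1$ has four distinct positive roots. By a theorem of
Morton \cite{Morton}, infinitely many fibered knots have this polynomial.
Their Levine--Tristram signatures all vanish, but Corollary~\ref{cor:main}
shows that no two of them are concordant.

\paragraph{Example B.}
The reverse of a generic fibered knot is generic. So such a knot is concordant
to its reverse only if it is invertible. The knot $8_{17}$ satisfies the
criterion of Example~A, and in this case we recover a theorem of Kirk and
Livingston \cite{KL}.

\medskip

Only the homology of $W$ was used in the proof, so Theorem~\ref{thm:main}
holds equally for disks in topological homology 4-balls. Condition (b) was
needed only in Step~4 of Proposition~\ref{prop:abelian}, where the sphere has
too many complex vector fields for the argument of Step~3. We expect that it
can be dropped.

The irreducibility of $\Delta$ is a more serious matter. There are non-trivial
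fibered ribbon knots, so some hypothesis is needed. One would like to show in
general that the monodromy of a slice fibered knot extends over a handlebody,
as it does in the homotopically ribbon case \cite{CG}. The invariant
Lagrangian of Proposition~\ref{prop:Lagrangian} exists for every slice fibered
knot, and by Lemma~\ref{lem:defined} it is defined over a finitely generated
invariant group. We do not know how to extract compressing disks from it.

\end{document}
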